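\documentclass[11pt]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{The Kato problem for degenerate monotone operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Kato square root theorem for nonlinear systems $Lu=-w^{-1}\dv(w\,a(x,\nabla u))$. Here $w$ is an $A_2$ weight, and $a$ is measurable in $x$ and strongly monotone and Lipschitz in the gradient. No variational structure or smallness is assumed. Under a Dini condition in the gradient variable, which is void for linear operators, the square root of $L$ in the sense of Barbu and Brezis has domain $H^1(w)$, and $\|L^{1/2}f\|_{L^2(w)}\approx\|\nabla f\|_{L^2(w)}$. Without this condition the theorem is false, even for systems on the line that are arbitrarily close to $-d^2/dx^2$.
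\end{abstract}
\maketitle

\section{Introduction}

In this paper we solve the Kato square root problem for a class of nonlinear elliptic systems whose coefficients are merely measurable and whose ellipticity may degenerate like a Muckenhoupt weight.

We first recall the linear theory. The problem, which goes back to Kato \cite{Kato}, is to prove that $\|L^{1/2}f\|_2\approx\|\nabla f\|_2$ when $L=-\dv A\nabla$ and $A$ is bounded, complex and elliptic. It was solved on the line by Coifman, McIntosh and Meyer \cite{CMM}, in every dimension by Auscher, Hofmann, Lacey, McIntosh and Tchamitchian \cite{AHLMT}, and for systems in \cite{AHMT}. Cruz-Uribe and Rios \cite{CR1} allowed the ellipticity to be governed by an $A_2$ weight, assuming Gaussian bounds for the heat kernel. They removed that assumption in \cite{CR2}, and Auscher, Ros\'en and Rule \cite{ARR} treated weighted systems. Recent work covers weighted parabolic \cite{AEN}, anisotropic \cite{BR}, kinetic \cite{Ny} and nonlocal \cite{Ha} operators. All of these are linear.

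The problem does not need linearity. Barbu \cite{Ba1} and Brezis \cite{Br1} defined the square root of a maximal monotone operator $L$ by solving
\begin{equation}\label{ext}
U''(t)=LU(t)\quad(t>0),\qquad U(0)=f,\qquad U\text{ bounded},
\end{equation}
and setting $L^{1/2}f=-U'(0)$ when this derivative exists. For linear $L$ this is the usual square root. Brezis showed that if $L$ is the gradient of a convex energy, then the domain of $L^{1/2}$ is the energy space. This corresponds to the self-adjoint case of Kato's problem. We know of no result for nonlinear operators with rough coefficients that do not come from an energy.

Let $\M=\R^{N\times n}$. Write $\av{F}_Q$ for the Lebesgue mean of $F$ on a cube $Q\subset\R^n$, and let $w\in A_2$, that is, $[w]_{A_2}=\sup_Q\av w_Q\av{w^{-1}}_Q<\infty$. Let $\cM=\cM(\lambda,\Lambda)$ be the class of fields $a:\R^n\times\M\to\M$, measurable in $x$, such that $a(x,0)=0$ and
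\[
(a(x,\xi)-a(x,\zeta))\cdot(\xi-\zeta)\ge\lambda|\xi-\zeta|^2,\qquad |a(x,\xi)-a(x,\zeta)|\le\Lambda|\xi-\zeta|.
\]
We consider the operator
\[
Lu=-w^{-1}\dv\big(w\,a(x,\nabla u)\big)
\]
on $L^2(w)$, acting on functions with values in $\R^N$. Its departure from linearity is measured by
\[
\omega(r)=\sup_{x,\ \xi,\ |h|\le r}|a(x,\xi+h)-2a(x,\xi)+a(x,\xi-h)|,\qquad \kappa(T)=\int_0^T\frac{\omega(r)}{r^2}\,dr .
\]

\begin{theorem}\label{main}
Let $w\in A_2$ and $a\in\cM$, and suppose that $\kappa=\kappa(\infty)<\infty$. Then $D(L^{1/2})=H^1(w)$, and
\[
C^{-1}\|\nabla f\|_{L^2(w)}\le\|L^{1/2}f\|_{L^2(w)}\le C\|\nabla f\|_{L^2(w)},
\]
where $C$ depends only on $n,N,\lambda,\Lambda,[w]_{A_2}$ and $\kappa$. Moreover, the solution of $\partial_tu+Lu=0$ with $u(0)=f\in L^2(w)$ has $\partial_tu\in L^2(dw\,dt)$ if and only if $f\in H^1(w)$, and $\|\partial_tu\|_{L^2(dw\,dt)}\approx\|\nabla f\|_{L^2(w)}$.
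\end{theorem}

A complex linear system is a real one of twice the size, and it has $\kappa=0$. So Theorem \ref{main} contains the weighted linear theorem, which our proof does not assume. The hypothesis also holds whenever $\omega(r)\le C\min(r^{1+\alpha},r^{1-\alpha})$ with $\alpha>0$. An example is $A(x)\xi+B(x)\xi(1+|\xi|^2)^{-1/2}$, with $A$ elliptic and $\|B\|_\infty$ below its ellipticity constant. In general the hypothesis says that $\xi\mapsto a(\cdot,\xi)$ lies in the Besov class $\dot B^1_{\infty,1}$, familiar from Peller's theorem on operator Lipschitz functions \cite{Pe}.

The upper bound comes from the fact that every Sobolev function is close to a solution on most cubes. Put
\[
\beta(f,Q)=\ell(Q)^{-1}\inf\big\{\|f-u\|_{L^2(Q,w)}:\ Lu=0\text{ in }Q\big\}.
\]

\begin{theorem}\label{approx}
Let $w\in A_2$ and $a\in\cM$. If $f\in H^1(Q_0,w)$ and $|\nabla f|\le T\le\infty$, then, summing over the dyadic subcubes of $Q_0$,
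\[
\sum_R\beta(f,R)^2\le Ce^{C\kappa(T)}\|\nabla f\|^2_{L^2(Q_0,w)} .
\]
If $f\in H^1(w)$ and $|\nabla f|\le T$, then $\|L^{1/2}f\|_{L^2(w)}\le Ce^{C\kappa(T)}\|\nabla f\|_{L^2(w)}$. Here $C=C(n,N,\lambda,\Lambda,[w]_{A_2})$.
\end{theorem}

With affine functions in place of solutions this is Dorronsoro's theorem \cite{Do}; for approximation by harmonic functions in metric spaces see Hyde \cite{Hy}. Our last result shows that the condition on $\omega$ cannot be dropped, and that the exponential cannot be improved.

\begin{theorem}\label{counter}
Let $n=1$, $w=1$ and $\varepsilon>0$. For some $N$ there is a field $a$, smooth in $\xi$, such that $a(x,\xi)-\xi$ is $\varepsilon$-Lipschitz in $\xi$ and some compactly supported Lipschitz function is not in $D(L^{1/2})$. For the same $N$ and each $l\ge1$ there is such a field with $\kappa(\infty)\le Cl$, and a function with $\|f'\|_2\le2$ and $\|L^{1/2}f\|_2\ge c\,2^{l/2}$.
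\end{theorem}

We do not treat operators of $p$-Laplace growth, and we do not know whether the condition on $\omega$ is needed for scalar equations.

After preliminaries in Sections \ref{s:op} and \ref{s:w}, the proof has five steps. Section \ref{s:sq} replaces $L^{1/2}$ by a square function, and Section \ref{s:car} reduces the upper bound to a Carleson measure estimate. As in the $Tb$ method of \cite{AT,AHLMT,CR1}, we use solutions with nearly affine behavior as test functions. But they can no longer be superposed, and we proceed differently from there. In Section \ref{s:test} we use Hilbert's inequality, in the way it is used for triangular truncation in \cite{KP}, to obtain a corona decomposition in the sense of \cite{DS}. In Section \ref{s:newton} we refine it by a Newton iteration with smoothing, in the spirit of Nash and Moser. The errors are controlled by Meyers' estimate, as in nonlinear homogenization \cite{AFK}. The lower bound no longer follows by duality, and is proved in Section \ref{s:lower}. Section \ref{s:counter} contains the counterexample.

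Constants $C,c$ are \emph{structural}, that is, they depend only on $n,N,\lambda,\Lambda,[w]_{A_2}$, unless we say otherwise. We write $dw=w\,dx$, and $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(w)$. Further, $\|F\|_Q=\|F\chi_Q\|$ and $\|F\|_{s,Q}=(w(Q)^{-1}\int_Q|F|^s\,dw)^{1/s}$. All Sobolev spaces carry the weight $w$, and we usually omit $x$ from $a(x,\xi)$.

\section{Degenerate Monotone Operators}\label{s:op}

We say that $u\in D(L)$ and $Lu=g$ if $u\in H^1(w)$, $g\in L^2(w)$ and $\langle a(\nabla u),\nabla\phi\rangle=\langle g,\phi\rangle$ for all $\phi\in H^1(w)$. By the Minty--Browder theorem $L$ is maximal monotone, so $J_s=(I+sL)^{-1}$ is a contraction. Testing with $J_sf-f$ gives $\|f-J_sf\|\le Cs^{1/2}\|\nabla f\|$, so $D(L)$ is dense. Monotonicity, applied to $J_sf$ and $J_tf$, gives
\begin{equation}\label{mono}
\|f-J_sf\|\le\|f-J_tf\|\le(t/s)\|f-J_sf\|\qquad(s\le t).
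\end{equation}

We use the following facts from \cite{Ba1,Ba2,Br1,Br2}. The operator $-L$ generates a contraction semigroup $e^{-tL}$. If $u(t)=e^{-tL}f$ is locally Lipschitz, which is the case for $f\in D(L)$, then $u'=-Lu$ a.e.\ and $\|u'\|$ is nonincreasing. For each $f\in L^2(w)$, problem \eqref{ext} has a unique solution that is continuous on $[0,\infty)$ and in $W^{2,2}_{\rm loc}$ on $(0,\infty)$. If $f\in D(L)$, then $U''$ is square integrable on $(0,\infty)$. The maps $f\mapsto U(t)$ form a contraction semigroup, and so
\begin{equation}\label{sup}
\|L^{1/2}f\|=\sup_{t>0}\|U(t)-f\|/t=\sup_{t>0}\|U'(t)\|,
\end{equation}
where the value is $\infty$ exactly when $f\notin D(L^{1/2})$.

A \emph{solution in $Q$} is a function $u\in H^1(Q)$ with $\dv(w\,a(\nabla u))=0$ weakly in $Q$. Each class $g+H^1_0(Q)$ contains exactly one solution $u$. If $\dv(w\sigma)=0$ in $Q$, then testing with $u-g$ gives
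\begin{equation}\label{res}
\|\nabla(u-g)\|_Q\le\lambda^{-1}\|a(\nabla g)-\sigma\|_Q .
\end{equation}
If $b$ is a solution in $Q$, the \emph{shift of $a$ by $b$} is the field equal to $a(x,\nabla b+\xi)-a(x,\nabla b)$ for $x\in Q$, and to $a$ elsewhere. It belongs to $\cM$, and its modulus $\omega$ is no larger than that of $a$. Its solutions in subcubes of $Q$ are the functions $u-b$, where $u$ is a solution for $a$. Thus estimates for solutions, such as Caccioppoli's inequality, hold for differences of solutions.

Let $a_r$ be the convolution of $a$ in $\xi$ with a smooth even probability density at scale $r$, supported in $|\xi|\le r$. Its derivative $\partial a_r$ in $\xi$ is elliptic with constants $\lambda,\Lambda$. Fix $\theta\in(0,1)$, to be specified in Section \ref{s:w}, and put
\[
\epsilon(r)=\frac{\omega(r)}r\le2\Lambda,\qquad\tilde\epsilon(r)=\sum_{i\ge0}2^{-i\theta}\epsilon(2^ir),\qquad\mu(r)=\sum_{j\ge0}\tilde\epsilon(2^{-j}r).
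\]
Since $\omega$ is nondecreasing, $\epsilon(s)\le2\int_s^{2s}\omega(t)t^{-2}dt$, and so
\begin{equation}\label{mu}
\mu(r)\le C\sum_{s\in2^{\mathbb Z}r}\min(1,r/s)^\theta\epsilon(s)\le C(1+\kappa(r)).
\end{equation}

\begin{lemma}\label{taylor}
For all $\xi,h\in\M$ and $r>0$,
\begin{align}
|a(\xi+h)-a(\xi)-\partial a_r(\xi)h|&\le C\tilde\epsilon(r)\,r\,(1+|h|/r)^{1+\theta},\label{T1}\\
|\partial a_{r/2}(\xi+h)-\partial a_r(\xi)|&\le C\tilde\epsilon(r)(1+|h|/r)^{\theta}.\label{T2}
\end{align}
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{moll}
|a-a_r|\le\omega(r),\qquad|\partial^2a_r|\le C\omega(r)r^{-2},\qquad|\partial a_{r/2}-\partial a_r|\le C\epsilon(r).
\end{equation}
The first two bounds hold because the kernels are even. The third follows from them by Landau's inequality for $a_{r/2}-a_r$. Let $i\ge0$ be minimal with $|h|\le s=2^ir$. Replace $a$, $a_r$ and $a_{r/2}$ by $a_s$, and use Taylor's formula. By \eqref{moll}, the left sides of \eqref{T1} and \eqref{T2} are at most $Cs\Sigma$ and $C\Sigma$, where $\Sigma=\sum_{l=0}^i\epsilon(2^lr)\le2^{i\theta}\tilde\epsilon(r)$.
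\end{proof}

\section{Weighted Norm Inequalities}\label{s:w}

The measure $dw$ is doubling, and $w\in A_q$ for all $q<2$ close to $2$. For a suitable such $q$, by \cite{FKS},
\begin{equation}\label{poinc}
|\av F_Q|\le C\|F\|_{q,Q},\qquad\inf_c\|g-c\|_{2,Q}\le C\ell(Q)\|\nabla g\|_{q,Q}.
\end{equation}
We may take $c=0$ if $g\in H^1_0(Q)$, or if $g$ vanishes on a fixed fraction of $Q$. The operator $M_qF(x)=\sup_{Q\ni x}\|F\|_{q,Q}$ is bounded on $L^2(w)$. Note also that $\av{\nabla g}_Q=0$ for $g\in H^1_0(Q)$.

The next lemma is Meyers' estimate.

\begin{lemma}\label{meyers}
There is a structural $p\in(2,3)$ such that, if $u$ is a solution in $Q$:
\begin{enumerate}
\item[(i)] $\|\nabla u\|_{p,\tau Q}\le C_\tau\ell(Q)^{-1}\inf_c\|u-c\|_{2,Q}\le C_\tau\|\nabla u\|_{2,Q}$ for $0<\tau<1$;
\item[(ii)] if $u\in g+H^1_0(Q)$, then $\|\nabla u\|_{s,Q}\le C\|\nabla g\|_{s,Q}$ for $s=2$ and $s=p$.
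\end{enumerate}
\end{lemma}

\begin{proof}
For (ii), extend $v=u-g$ and $G=\nabla g$ by zero. Given any cube $P$, test with $\chi^2(v-c)$, where $\chi$ is a cutoff for $P$ supported in $2P$. If $2P\not\subset Q$ we take $c=0$; in that case $v$ vanishes on a fixed fraction of $3P$. By \eqref{poinc},
\[
\|\nabla v\|_{2,P}\le C\|\nabla v\|_{q,3P}+C\|G\|_{2,3P}.
\]
Gehring's lemma for doubling measures \cite{ZG}, together with \eqref{res}, gives (ii). The same argument inside $Q$, with $G=0$, gives (i).
\end{proof}

From now on $\theta=p/2-1$. Define the seminorm
\[
\Omega_R(g)=\ell(R)^{-1}\inf_c\|g-c-\av{\nabla g}_R\,x\|_R .
\]

\begin{lemma}\label{dorr}
If $g\in H^1(Q)$, then $\sum_R\Omega_R(g)^2\le C\|\nabla g\|_Q^2$, where $R$ runs over the dyadic subcubes of $Q$.
\end{lemma}

\begin{proof}
Reflect $g$ and $w|_Q$ repeatedly in the faces of $Q$; this preserves the $A_2$ condition. Subtract a constant from $g$ and multiply by a cutoff. It is then enough to prove the bound for $g\in H^1(w)$, with $\|\nabla g\|^2$ on the right.

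Let $P_t$ be convolution with a radial bump function $\varphi_t$, and let $A_t$ be the dyadic averaging operator at scale $t$. For $\ell(R)/2<t\le\ell(R)$, \eqref{poinc} gives
\[
\Omega_R(g)\le Ct^{-1}\|g-P_tg\|_R+C\|(P_t-A_t)\nabla g\|_R .
\]
Also $g-P_tg=\int_0^t\psi_s*\nabla g\,ds$, where $\psi(y)=\varphi(y)y$ has mean zero. Now use Hardy's inequality and the bounds
\[
\int_0^\infty\big(\|\psi_t*F\|^2+\|(P_t-A_t)F\|^2\big)\frac{dt}t\le C\|F\|^2,
\]
which are Lemmas 3.6 and 4.2 in the arXiv version of \cite{CR1}.
\end{proof}

\subsection*{Trees}
Let $m$ be a large power of $2$. The \emph{children} of a cube are the $m^n$ equal cubes into which it divides. Let $F\in L^2(Q,w)$. A proper descendant $R$ of $Q$ is \emph{bad for $F$} if it touches $\partial Q$, or else $\|F\|_{2,2R}>K\|F\|_{2,Q}$. By the $A_\infty$ property and the maximal theorem, we can fix structural $m$ and $K$ so that
\begin{equation}\label{bad}
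\text{the union of the bad cubes has $w$-measure at most }w(Q)/4 .
\end{equation}

A \emph{tree} $\cR$ with top $Q_0$ is a finite set, consisting of $Q_0$ and some of its descendants, that contains the parent of each member other than $Q_0$. A set $\cT\subset\cR$ containing $Q_0$ \emph{splits} $\cR$ into trees $\cR_Q$, $Q\in\cT$. Here $R\in\cR_Q$ when $Q$ is the smallest member of $\cT$ containing $R$. We construct $\cT$ from the top down, by naming the \emph{successors} of each member, and we write $w(\cT)=\sum_{Q\in\cT}w(Q)$.

For a vector or matrix valued function $X$ on $\cR$, define the seminorm
\[
[X]_\cR^2=\max_{\cF\subset\cR}\sum_{R\in\cF}|X_R-X_{\pi R}|^2w(R).
\]
Here $\pi R$ is the smallest member of $\cF$ strictly containing $R$, and terms with no such member are omitted. Clearly
\begin{equation}\label{leib}
[XY]\le C\sup|X|\,[Y]+C\sup|Y|\,[X],\qquad[X^{-1}]\le C\sup|X^{-1}|^2\,[X].
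\end{equation}

\begin{lemma}\label{var}
\textup{(i)} For every splitting,
\[
\sum_{Q\in\cT}[X]^2_{\cR_Q}\le[X]^2_\cR\le\sum_{Q\in\cT}\Big([X]^2_{\cR_Q}+4w(Q)\sup_{\cR_Q}|X|^2\Big).
\]
\textup{(ii)} If $X_R=\av G_R$ for a fixed function $G$, then $[X]^2_\cR\le Cw(Q_0)\sup_\cR|X|^2$.
\end{lemma}

\begin{proof}
For the first inequality in (i), take the union of the optimal families. For the second, consider the pairs $R,\pi R$ that lie in different trees. For fixed $Q$, the cubes $R\in\cR_Q$ with $\pi R\notin\cR_Q$ are disjoint subcubes of $Q$. So are the cubes $R\notin\cR_Q$ with $\pi R\in\cR_Q$. This gives the last term.

For (ii), suppose first that each cube of $\cR$ has all or none of its children in $\cR$. Replacing $G$ by its means on the minimal cubes, we may assume that $|G|\le\sup|X|$. Let $\Delta_I$ be the dyadic martingale differences. Since $w\in A_2$, we have $\sum_{I\subset Q_0}\|\Delta_IG\|^2\approx\|G-\av G_{Q_0}\|^2_{Q_0}$; see \cite{Wi}. For $P\in\cF$, let $G_P$ be the sum of the $\Delta_IG$ with $I\subset P$ and $I$ not contained in any $R$ with $\pi R=P$. Then $G_P=X_R-X_P$ on each such $R$. Different $P$ use different $I$, so $\sum_P\|G_P\|^2\le C\|G\|_{Q_0}^2$.

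In general, let $\cT$ consist of $Q_0$ and the members of $\cR$ that have a sibling outside $\cR$. The missing siblings are disjoint, so $w(\cT)\le Cw(Q_0)$. The first case applies to each $\cR_Q$, and (i) finishes the proof.
\end{proof}

\section{Reduction to a Square Function Estimate}\label{s:sq}

In this section $a\in\cM$ is arbitrary. For $f\in L^2(w)$ define
\[
\cS(f)^2=\int_0^\infty\|f-J_{t^2}f\|^2\,\frac{dt}{t^3},\qquad g_j=J_{4^j}f,\qquad\gamma_j=2^{-j}\|f-g_j\|.
\]
We write $\cS_a$ and $\beta_a$ when the field must be named. By \eqref{mono}, $\gamma_j\approx\gamma_{j+1}$ and $\cS(f)^2\approx\sum_j\gamma_j^2$. Since $\|Lg_j\|=2^{-j}\gamma_j$, strong monotonicity gives
\begin{equation}\label{incr}
\|\nabla(g_j-g_{j+1})\|\le C\gamma_j .
\end{equation}
Let $g=J_sf$. Then $\|g-J_tg\|$ is at most $t\|Lg\|$, and also at most $2\|f-g\|+\|f-J_tf\|$. Using these bounds for $t\le s$ and $t\ge s$ respectively, we obtain from \eqref{mono}
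\begin{equation}\label{SJ}
\cS(J_sf)\le3\cS(f).
\end{equation}

\begin{lemma}\label{compare}
Let $g\in H^1(w)$ satisfy $|\langle a(\nabla g),\nabla\phi\rangle|\le B(\|\nabla\phi\|+\|\phi\|/t)$ for all $\phi\in H^1(w)$. Then $\|f-J_{t^2}f\|\le C(\|f-g\|+tB)$.
\end{lemma}

\begin{proof}
With $\phi=J_{t^2}f-g$ we have $\|\phi\|^2+\lambda t^2\|\nabla\phi\|^2\le\langle f-g,\phi\rangle-t^2\langle a(\nabla g),\nabla\phi\rangle$.
\end{proof}

\begin{proposition}\label{equiv}
For every $f\in L^2(w)$,
\[
\|L^{1/2}f\|^2\approx\cS(f)^2\approx\int_0^\infty\|\partial_te^{-tL}f\|^2\,dt .
\]
\end{proposition}

\begin{proof}
\emph{The square root.} Let $f\in D(L^{1/2})$ and $y=U'$. The function $\Phi(t)=\frac12\|U(t+h)-U(t)\|^2$ is bounded, and
\[
\Phi''\ge\|y(t+h)-y(t)\|^2+\lambda\|\nabla U(t+h)-\nabla U(t)\|^2 .
\]
A bounded nonnegative convex function satisfies $\int_0^\infty t\Phi''\,dt\le\Phi(0)$. Dividing by $h^2$ and letting $h\to0$, we get
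\begin{equation}\label{energy}
\mathcal E^2:=\int_0^\infty t\big(\|y'\|^2+\|\nabla y\|^2\big)\,dt\le C\|L^{1/2}f\|^2 .
\end{equation}
Apply Lemma \ref{compare} with $g=U(t)-ty(t)$ and $B=t\|y'(t)\|+\Lambda t\|\nabla y(t)\|$. Since $f-g=\int_0^tsy'(s)\,ds$, Hardy's inequality gives $\cS(f)\le C\mathcal E\le C\|L^{1/2}f\|$.

For the converse we may assume that $\cS(f)<\infty$. By \eqref{SJ} and \eqref{sup} we may also assume that $f\in D(L)$. Let $Y=(U-f)/t$, so that $tY'=y-Y$. Integration by parts gives
\[
-\int_0^\infty\langle LU,Y\rangle\,dt=\frac12\|y(0)\|^2+\int_0^\infty\|y-Y\|^2\frac{dt}t .
\]
For $2^{j-1}<t\le2^j$, monotonicity and $\langle Lg_j,f-g_j\rangle\ge0$ give
\[
\langle LU,U-f\rangle\ge\langle Lg_j,U-f\rangle-\|y'\|\,\|f-g_j\| .
\]
Put $I_j=\int_0^{2^j}Y\,dt$ and sum by parts. The boundary terms vanish, because $\|Lg_j\|\|I_j\|\le\gamma_j\|y(0)\|$. Thus
\[
\tfrac12\|y(0)\|^2\le C\mathcal E\,\cS(f)+\sum_j|\langle Lg_j-Lg_{j+1},I_j\rangle| .
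\]
Let $T=2^j$ and $K_j=\int_T^{2T}y\,dt$. By \eqref{incr}, the $j$th term is at most $C\gamma_j(\|\nabla K_j\|+T^{-1}\|I_j-K_j\|)$. We have $\|\nabla K_j\|^2\le\int_T^{2T}t\|\nabla y\|^2dt$. Also $I_j=\int_0^Ty(t)\log(T/t)\,dt$, so another integration by parts gives
\[
T^{-2}\|I_j-K_j\|^2\le C\Big(\int_0^{2T}(t/T)^{1/2}\|y'\|\,dt\Big)^2\le C\int_0^{2T}(t/T)^{1/2}\,t\|y'\|^2dt .
\]
Summing in $j$, we find $\|y(0)\|^2\le C\mathcal E\,\cS(f)$. By \eqref{energy}, $\|L^{1/2}f\|\le C\cS(f)$.

\emph{The semigroup.} Let $u(s)=e^{-sL}f$, first with $f\in D(L)$. Fix $t>0$ and put $g=J_tf$, $d=\|f-g\|=t\|Lg\|$ and $I=\int_0^ts\|u'\|^2ds$. The energy inequality for $u-g$ gives $\int_0^t\|\nabla(u-g)\|^2ds\le Cd^2$. The energy inequality for the difference quotients of $u$, multiplied by $s^2$, gives $\lambda\int_0^ts^2\|\nabla u'\|^2ds\le I$. Finally,
\[
\|u'\|^2\le\Lambda\|\nabla(u-g)\|\|\nabla u'\|+\|Lg\|\|u'\| .
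\]
Hence $I\le CdI^{1/2}$, and so $\|u'(t)\|\le Ct^{-1}\|f-J_tf\|$. By approximation, $u$ is locally Lipschitz on $(0,\infty)$ and satisfies this bound for every $f\in L^2(w)$. Therefore $\int_0^\infty\|u'\|^2dt\le C\cS(f)^2$. The converse follows from Hardy's inequality and Lemma \ref{compare}, with $g=u(t^2)$ and $B=t\|u'(t^2)\|$.
\end{proof}

There are $2^n$ dyadic grids such that every cube $P$ lies in a cube of one of them with side at most $6\ell(P)$ \cite{Le}. We call these the shifted grids. Applying this to $2P$, we see that $P\subset R^\circ:=\frac{11}{12}R$ for a cube $R$ of a shifted grid with $\ell(R)\le12\ell(P)$.

\begin{lemma}\label{betaS}
\textup{(i)} Let $\cF$ be a family of cubes such that, for each $j$, those with $2^{j-1}<\ell(Q)\le2^j$ have overlap at most $B$. Then $\sum_{Q\in\cF}\beta(f,Q)^2\le CB\,\cS(f)^2$.

\textup{(ii)} With $P$ running over the dyadic cubes and $R$ over the shifted grids,
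\[
\cS(f)^2\le C\sum_P\beta(f,3P)^2\le C\sum_R\beta(f,R^\circ)^2\le C\sum_R\beta(f,R)^2 .
\]
\end{lemma}

\begin{proof}
For (i), let $u$ be the solution in $g_j+H^1_0(Q)$. Testing with $g_j-u$ and using \eqref{poinc} gives $\|g_j-u\|_Q\le C\ell(Q)^2\|Lg_j\|_Q\le C\|f-g_j\|_Q$.

In (ii) only the first inequality needs proof. Fix $t=2^j$. For each dyadic $P$ of side $t$ take a solution $u_P$ in $3P$, and suppose that $B^2=t^{-2}\sum_P\|f-u_P\|^2_{3P}$ is finite. Let $\{\chi_P\}$ be a smooth partition of unity with $\chi_P$ supported in $2P$, and put $g=\sum\chi_Pu_P$. Then $\|f-g\|\le CtB$. Caccioppoli's inequality, applied to $u_P$ and to $u_P-u_{P'}$, shows that $g\in H^1(w)$ and $\sum_P\|\nabla(g-u_P)\|_{2P}^2\le CB^2$. Since
\[
\langle a(\nabla g),\nabla\phi\rangle=\sum_P\langle a(\nabla g)-a(\nabla u_P),\nabla(\chi_P\phi)\rangle,
\]
Lemma \ref{compare} gives $\gamma_j\le CB$. Optimize over the $u_P$ and sum in $j$.
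\end{proof}

\section{Reduction to a Carleson Measure Estimate}\label{s:car}

Let $\cR$ be a tree with top $Q_0$, and let $G\in L^2(Q_0,w)$. A \emph{$\rho$-approximation} of $G$ consists of a splitting $\cT$ and, for each $Q\in\cT$, a solution $b_Q$ in $Q$ such that
\[
|\av{G-\nabla b_Q}_R|\le\rho\qquad(R\in\cR_Q).
\]
Its \emph{cost} is
\[
\rho^2w(\cT)+\sum_{Q\in\cT}\sum_{R\in\cR_Q}\Omega_R(b_Q)^2 .
\]

\begin{proposition}\label{carl}
Suppose that $|\av G_R|\le r$ on $\cR$ and $\kappa(r)<\infty$. Then there are arbitrarily small $\rho$ for which $G$ has a $\rho$-approximation of cost at most $Ce^{C\kappa(r)}r^2w(Q_0)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{approx}, given Proposition \ref{carl}]
Any finite set of cubes from a dyadic grid is covered by a structural number of trees. So for the first assertion it suffices to sum over one tree $\cR$ inside $Q_0$. Split $\cR$ by taking as successors of $Q$ the maximal $R$ with $\|\nabla f\|_{q,R}>2\|\nabla f\|_{q,Q}$. These cover at most half of $Q$ in $w$-measure. The boundedness of $M_q$ therefore gives
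\begin{equation}\label{principal}
\sum_{Q\in\cT}\|\nabla f\|^2_{q,Q}\,w(Q)\le C\|\nabla f\|^2_{Q_0}.
\end{equation}
On $\cR_Q$ apply Proposition \ref{carl} with $G=\nabla f$ and $r=\min(T,C\|\nabla f\|_{q,Q})$. (If $r=0$, then $f$ is constant on $Q$.) Let $b$ be the solution attached to $R$. Adding a constant to $b$, we see that
\[
\beta(f,R)\le\Omega_R(f)+\Omega_R(b)+C\rho\,w(R)^{1/2}.
\]
Square, sum and let $\rho\to0$. Lemma \ref{dorr} and \eqref{principal} give the first assertion. The second follows from Lemma \ref{betaS} and Proposition \ref{equiv}.
\end{proof}

Approximations can be refined as follows. Start with a $\rho$-approximation of $G$. Suppose that on each $\cR_Q$ the function $G-\nabla b_Q$ has a $\rho'$-approximation, for the shift of $a$ by $b_Q$, of cost at most $C\rho^2w(Q)$. Adding $b_Q$ to the new solutions gives a $\rho'$-approximation of $G$. The cost is multiplied by at most $2C+2$.

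\section{Construction of the Test Functions}\label{s:test}

The results of this section hold for every $a\in\cM$.

\begin{lemma}\label{corona}
Let $h\in\M$ and $\delta>0$, with $|h|\le B\delta$. For a cube $Q$, let $\phi_Q$ be the solution in $hx+H^1_0(Q)$. Every tree $\cR$ with top $Q_0$ has a splitting with $w(\cT)\le C_Bw(Q_0)$ such that
\[
|\av{\nabla\phi_Q}_R-h|\le\delta\qquad(Q\in\cT,\ R\in\cR_Q),
\]
and no $R\in\cR_Q\setminus\{Q\}$ is bad for $\nabla\phi_Q$.
\end{lemma}

\begin{proof}
For any cube $P$, take as its successors the maximal proper descendants $R$ that are bad for $\nabla\phi_P$ or satisfy $|\av{\nabla\phi_P}_R-h|>\delta$. Fix $Q$. Let $\cG_0=\{Q\}$, and let $\cG_{i+1}$ consist of the successors of the members of $\cG_i$. We will find $J=J(B)$, independent of $Q$, such that $w(\cG_J)\le w(Q)/2$. Iterating this from $Q=Q_0$ gives $\sum_iw(\cG_i)\le2Jw(Q_0)$, and we may take $\cT=\cR\cap\bigcup_i\cG_i$.

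Extending each term by zero, put
\[
v_i=\sum_{P\in\cG_i}(\phi_P-hx),\qquad\sigma_i=a(h+\nabla v_i)\chi_Q .
\]
Then $\|\nabla v_i\|^2+\|\sigma_i\|^2\le C|h|^2w(Q)$. If $j\ge i$, the restriction of $v_j$ to each $P\in\cG_i$ lies in $H^1_0(P)$. Hence
\begin{equation}\label{triang}
\langle\sigma_i,\nabla v_j\rangle=0\qquad(j\ge i).
\end{equation}
For $i<j$, \eqref{triang} and monotonicity give
\[
-\langle\sigma_j,\nabla v_i\rangle=\langle\sigma_i-\sigma_j,\nabla v_i-\nabla v_j\rangle\ge\lambda\|\nabla(v_i-v_j)\|^2 .
\]
Suppose that $w(\cG_J)>w(Q)/2$, and let $i<j\le J$. By \eqref{bad}, the cubes $R\in\cG_{i+1}$ that are not bad have total measure at least $w(Q)/4$. On each of them, $|\av{\nabla v_i}_R|>\delta$ and $\av{\nabla v_j}_R=0$. By \eqref{poinc} it follows that $-\langle\sigma_j,\nabla v_i\rangle\ge c\delta^2w(Q)$. Now \eqref{triang} and Hilbert's inequality give
\[
c\delta^2w(Q)\sum_{0\le i<j\le J}\frac1{j-i}\le\Big|\sum_{\substack{0\le i,j\le J\\ i\ne j}}\frac{\langle\sigma_j,\nabla v_i\rangle}{j-i}\Big|\le C(J+1)|h|^2w(Q).
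\]
The sum on the left is at least $(J+1)(\log J-1)$. So $\log J\le1+CB^2$, and any larger $J$ has the required property.
\end{proof}

\begin{lemma}\label{crude}
If $|\av G_R|\le r$ on $\cR$, then $G$ has an $r/6$-approximation of cost at most $Cr^2w(Q_0)$.
\end{lemma}

\begin{proof}
Take as successors of $Q$ the maximal $R$ with $|\av G_R-\av G_Q|>r/12$. By Lemma \ref{var}(ii), $w(\cT)\le Cw(Q_0)$. On each $\cR_Q$ apply Lemma \ref{corona} with $h=\av G_Q$ and $\delta=r/12$. Lemma \ref{dorr} bounds the cost.
\end{proof}

\section{Proof of the Carleson Measure Estimate}\label{s:newton}

Each use of Lemma \ref{crude} multiplies the cost by a constant. The next lemma crosses any number of scales at bounded cost, provided that $a$ is nearly linear at those scales.

\begin{lemma}\label{newton}
There is a structural $\eta>0$ with the following property. If $|\av G_R|\le r$ on $\cR$ and $\sum_{0\le j<k}\tilde\epsilon(2^{-j}r)\le\eta$, then $G$ has a $3\cdot2^{-k}r$-approximation of cost at most $Cr^2w(Q_0)$, with $C$ independent of $k$.
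\end{lemma}

\begin{proof}
Replacing $a(\xi)$ by $a(r\xi)/r$, we assume that $r=1$. Put $r_j=2^{-j}$ and $\epsilon_j=\tilde\epsilon(r_j)$. A \emph{frame} for a linear system is a family of solutions $\Phi c$ depending linearly on $c\in\M$. Thus $\nabla\Phi(x)$ is a linear map of $\M$, and $\Phi$ is a solution of $Nn$ uncoupled copies of the system.

\emph{Step 1: the initial frame.} Apply Lemma \ref{corona} to the copies of the system with matrix $A^0=\partial a_1(x,0)$, taking $h=I$ and $\delta=1/4$. We can treat the resulting trees separately. So we may assume that there is a frame $\Phi^0$ in $Q_0$, with affine boundary values of gradient $I$, such that
\begin{equation}\label{init}
|\av{\nabla\Phi^0}_R-I|\le\tfrac14\quad(R\in\cR),\qquad2R\subset Q_0,\quad\|\nabla\Phi^0\|_{2,2R}\le C_1\quad(R\ne Q_0).
\end{equation}
Put $\cT_0=\{Q_0\}$ and $b^0=0$.

\emph{Step 2: the iteration.} We construct splittings $\cT_0\subset\dots\subset\cT_k$. To each $Q\in\cT_j$ we attach a solution $b^j$ in $Q$, and a frame $\Phi^j$ in $Q$ for the matrix $A^j=\partial a_{r_j}(x,\nabla b^j)$. In a formula involving $R\in\cR$, the symbols $b^j,\Phi^j$ refer to $Q_j(R)$, the smallest member of $\cT_j$ containing $R$. Define
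\[
M^j_R=\av{\nabla\Phi^j}_R,\qquad c^j_R=(M^j_R)^{-1}\av{G-\nabla b^j}_R .
\]
We will maintain, for all $R\in\cR$,
\begin{equation}\label{ind}
|M^j_R-I|\le\tfrac12,\qquad\|\nabla\Phi^j\|_{p,R}\le C_2,\qquad|c^j_R|\le2r_j .
\end{equation}
Here $C_2$ depends only on $C_1$ and Lemma \ref{meyers}, and $\eta$ is chosen last. For $j=0$ these bounds follow from \eqref{init} and Lemma \ref{meyers}.

Suppose that level $j$ has been constructed, and that $Q$ has been placed in $\cT_{j+1}$. Define
\[
b^{j+1}=b^j+\Phi^jc^j_Q+z^j,\qquad\Phi^{j+1}=\Phi^j+Z^j,
\]
where $z^j,Z^j\in H^1_0(Q)$ are chosen so that $b^{j+1}$ is a solution and $\Phi^{j+1}$ is a frame for $A^{j+1}$.

Put $h=\nabla\Phi^jc^j_Q$, so that $\|h\|_{p,Q}\le Cr_j$. Apply \eqref{res} with $\sigma=a(\nabla b^j)+A^jh$, and use \eqref{T1}. Since $2(1+\theta)=p$, we get $\|\nabla z^j\|_{2,Q}\le C\epsilon_jr_j$. Next, Lemma \ref{meyers}(ii) for the shifted field gives $\|\nabla(b^{j+1}-b^j)\|_{p,Q}\le Cr_j$. By \eqref{res}, \eqref{T2} and H\"older's inequality,
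\[
\|\nabla Z^j\|_{2,Q}\le C\|(A^{j+1}-A^j)\nabla\Phi^j\|_{2,Q}\le C\epsilon_j .
\]
Thus $F=|\nabla z^j|/r_j+|\nabla Z^j|$ satisfies
\begin{equation}\label{small}
\|F\|_{2,Q}\le C\epsilon_j .
\end{equation}
The successors of $Q$ in $\cT_{j+1}$ are the maximal $R\in\cR$, $R\subsetneq Q$, for which one of the following holds:
\[
\text{(a) }R\in\cT_j;\qquad\text{(b) $R$ is bad for $F$};\qquad\text{(c) }|c^j_R-c^j_Q|>r_{j+1}.
\]
If $Q_{j+1}(R)=Q$, it follows that
\begin{equation}\label{small2}
\|F\|_{2,R}\le C\epsilon_j,\qquad\text{and if $R\ne Q$, then }2R\subset Q\text{ and }\|F\|_{2,2R}\le C\epsilon_j .
\end{equation}

We check \eqref{ind} at level $j+1$. On $R$ we have $\Phi^{j+1}=\Phi^0+\sum_{l\le j}Z^l$, so $|M^{j+1}_R-I|\le\frac14+C\eta\le\frac12$.

For the $L^p$ bound, let $i\le j+1$ be the largest index with $R\notin\cT_i$. By \eqref{init} and \eqref{small2}, $\Phi^i$ is a frame in $2R$ and $\|\nabla\Phi^i\|_{2,2R}\le C_1+C\eta\le2C_1$. Lemma \ref{meyers}(i) bounds $\|\nabla\Phi^i\|_{p,R}$. All later corrections are made on $R$ itself, so $\Phi^{j+1}-\Phi^i\in H^1_0(R)$. One application of Lemma \ref{meyers}(ii) then gives the bound $C_2$, independently of $j$. If there is no such $i$, then $R=Q_0$ and the boundary values are affine.

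Finally, $\av{G-\nabla b^{j+1}}_R=M^j_R(c^j_R-c^j_Q)-\av{\nabla z^j}_R$, with $Q=Q_{j+1}(R)$. Therefore $c^{j+1}_R=c^j_R-c^j_Q+E^j_R$, where
\begin{equation}\label{E}
E^j_R=-(M^{j+1}_R)^{-1}\big(\av{\nabla Z^j}_R(c^j_R-c^j_Q)+\av{\nabla z^j}_R\big),\qquad|E^j_R|\le C\epsilon_jr_j .
\end{equation}
Hence $|c^{j+1}_R|\le r_{j+1}+C\eta r_j\le2r_{j+1}$.

\emph{Step 3: counting.} Define $X^0=c^0$ and $X^{j+1}=X^j+E^j$. By induction, $X^j-c^j$ is constant on each tree of $\cT_j$. Put $N_j=r_j^2w(\cT_j)$ and $V_j=[X^j]^2_\cR$. A successor of $Q$ that is not of type (a) lies in the same tree of $\cT_j$ as $Q$. So (a), (b), (c) and \eqref{bad} give
\[
w(\cT_{j+1})\le w(\cT_j)+\tfrac14w(\cT_{j+1})+r_{j+1}^{-2}V_j ,
\]
that is, $N_{j+1}\le\frac13N_j+\frac43V_j$. With $W_j=w(Q_0)+\max_{i\le j}V_i$, induction gives $N_{j+1}\le2W_j$.

Let $\cR_Q$ be a tree of $\cT_{j+1}$. On it, $M^{j+1}_R$, $\av{\nabla Z^j}_R$ and $\av{\nabla z^j}_R$ are means of fixed functions. By \eqref{E}, \eqref{leib} and Lemma \ref{var}(ii),
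\[
[E^j]^2_{\cR_Q}\le C\epsilon_j^2\big([X^j]^2_{\cR_Q}+r_j^2w(Q)\big).
\]
Both halves of Lemma \ref{var}(i) now give $[E^j]_\cR^2\le C\epsilon_j^2(V_j+N_{j+1})\le C\epsilon_j^2W_j$. Hence $W_{j+1}\le(1+C\epsilon_j)^2W_j$. Also $V_0\le Cw(Q_0)$, by \eqref{leib} and Lemma \ref{var}(ii). We conclude that
\begin{equation}\label{count}
N_j\le Cw(Q_0)\qquad(j\le k).
\end{equation}

\emph{Step 4: the cost.} By \eqref{ind}, $|\av{G-\nabla b^k}_R|\le3r_k$. Summing the recursion, we have on $R$
\begin{equation}\label{expand}
b^k=\Phi^0y_{-1}+\sum_{0\le j<k}(z^j+Z^jy_j),\qquad y_j=\sum_{j<i<k}c^i_{Q_{i+1}(R)},\qquad|y_j|\le2r_j .
\end{equation}
Apply Lemma \ref{dorr} to $\Phi^0$ on $Q_0$, and to $z^j,Z^j$ on each cube of $\cT_{j+1}$. By \eqref{small} and \eqref{count},
\begin{equation}\label{cost}
\Big(\sum_{R\in\cR}\Omega_R(b^k)^2\Big)^{1/2}\le Cw(Q_0)^{1/2}+C\sum_{j<k}\epsilon_jN_{j+1}^{1/2}\le Cw(Q_0)^{1/2}.
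\end{equation}
This and \eqref{count} prove the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{carl}]
Let $r_j=2^{-j}r$ and $k_0=0$. Let $k_{i+1}$ be the least integer with $\sum_{k_i\le j<k_{i+1}}\tilde\epsilon(r_j)>\eta$, if there is one. By \eqref{mu}, this sequence ends after at most $C(1+\kappa(r))$ terms.

The zero solution is an $r_0$-approximation of cost $r^2w(Q_0)$. Given an $r_{k_i}$-approximation, Lemma \ref{newton} refines it to a $3r_{k_{i+1}-1}$-approximation. Lemma \ref{crude} refines that to an $r_{k_{i+1}}$-approximation. After the last $k_i$, Lemma \ref{newton} applies with arbitrarily large $k$. Each refinement multiplies the cost by a structural constant.
\end{proof}

This completes the proof of Theorem \ref{approx}.

\section{Proof of the Weighted Kato Theorem}\label{s:lower}

It remains to prove that $\|\nabla f\|\le C\cS(f)$. For a linear field $A(x)\xi$ this follows by the usual duality, as in \cite{CR1}. Indeed, if $f\in D(L)$, Theorem \ref{approx} for the transposed matrix gives
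\[
\lambda\|\nabla f\|^2\le\langle L^{1/2}f,(L^*)^{1/2}f\rangle\le C\|L^{1/2}f\|\|\nabla f\|,
\]
and $D(L)$ is dense in $H^1(w)$. By Proposition \ref{equiv},
\begin{equation}\label{linear}
\|\nabla f\|\le C\cS_A(f)\qquad(f\in H^1(w)).
\end{equation}
We first extend this to functions whose gradient stays mostly in a range where $a$ is nearly linear.

\begin{lemma}\label{pert}
There is a structural $\mu_0>0$ such that, if $\mu(r)\le\mu_0$ and $g\in H^1(w)$, then
\[
\|\nabla g\|^2\le C\cS(g)^2+C\int_{\{|\nabla g|>cr\}}|\nabla g|^2\,dw .
\]
\end{lemma}

\begin{proof}
Write $\mu=\mu(r)\le\eta$. By \eqref{moll} and \eqref{T2}, $a$ is $C^1$ in $\xi$. With $A=\partial a(x,0)$, and for $\rho=2^{-j}r$, $j\ge0$,
\begin{equation}\label{nearA}
|\partial a(x,\xi)-A|\le C\mu(1+|\xi|/r)^\theta,\qquad|\partial a_\rho(x,0)-A|\le C\mu .
\end{equation}
By \eqref{linear} and Lemma \ref{betaS}(ii), it suffices to estimate $\sum\beta_A(g,R^\circ)^2$ over a tree. Split the tree as in \eqref{principal}. For each top $Q$ choose $\rho\in2^{\mathbb Z}r$ comparable to $\|\nabla g\|_{q,Q}$, with $|\av{\nabla g}_R|\le\rho$ on $\cR_Q$.

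The tops with $\rho>r$ lie in $E=\{M_q\nabla g>2cr\}$. Apply Theorem \ref{approx} for $A$ on the maximal ones. Their subcubes contribute at most $C\int_E|\nabla g|^2dw$. On $E$ we have $M_q\nabla g\le2M_q(\chi_{\{|\nabla g|>cr\}}\nabla g)$, so this is bounded by the last term in the statement.

If $\rho\le r$, apply Lemma \ref{newton} on $\cR_Q$, with $\nabla g$ and $\rho$ in place of $G$ and $r$, and with $k$ large. Write $b$ for the solution attached to $R$. By \eqref{expand} and \eqref{small2}, $\|\nabla b\|_{2,R}\le C\rho$. Moreover,
\begin{equation}\label{bA}
\sum_{R\in\cR_Q}\beta_A(b,R)^2\le C\mu^2\rho^2w(Q).
\end{equation}
To see this, repeat \eqref{cost} with the seminorm $\beta_A(\cdot,R)$ in place of $\Omega_R$, and Theorem \ref{approx} for $A$ in place of Lemma \ref{dorr}. The terms $z^j,Z^j$ carry the factor $\sum\epsilon_j\le\mu$. The term $\Phi^0$ also gains a factor $\mu$: by \eqref{res} and \eqref{nearA}, it differs from a frame for $A$ by a function whose gradient has normalized $L^2$ norm at most $C\mu$.

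Let $u$ be a solution in $R$ that approximates $g$ at least as well as the constants do, and put $v=u-b$. By \eqref{poinc} and Lemma \ref{meyers}(i), $\|\nabla u\|_{p,R^\circ}+\|\nabla b\|_{p,R^\circ}\le C\rho\le Cr$. The field $\sigma=a(\nabla u)-a(\nabla b)$ satisfies $\dv(w\sigma)=0$, and by \eqref{nearA},
\[
|\sigma-A\nabla v|\le C\mu\big(1+|\nabla u|/r+|\nabla b|/r\big)^\theta|\nabla v| .
\]
Now \eqref{res}, H\"older's inequality and Lemma \ref{meyers}(i) give
\[
\beta_A(v,R^\circ)\le C\mu\,w(R)^{1/2}\|\nabla v\|_{p,R^\circ}\le C\mu\,\ell(R)^{-1}\inf_c\|v-c\|_R .
\]
Write $g=(g-u)+v+b$ and optimize over $u$. We obtain
\[
\beta_A(g,R^\circ)\le C\beta(g,R)+C\beta_A(b,R)+C\mu\big(\Omega_R(g)+\Omega_R(b)+2^{-k}\rho\,w(R)^{1/2}\big).
\]
Square, sum and let $k\to\infty$. By Lemma \ref{betaS}(i), \eqref{bA}, Lemma \ref{dorr}, the bound on the cost, and \eqref{principal}, these cubes contribute at most $C\cS(g)^2+C\mu^2\|\nabla g\|^2$. The last term is absorbed if $\mu_0$ is small.
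\end{proof}

\begin{lemma}\label{step}
Let $a,a'\in\cM$ both satisfy $\kappa(\infty)\le\kappa$. Suppose that $\mu(r)\le\mu_0$ for $a$, and that $|a-a'|\le Br$. Then $\cS_{a'}(f)\le C_{\kappa,B}\,\cS_a(f)$ for all $f\in H^1(w)$.
\end{lemma}

\begin{proof}
In this proof trees are dyadic (that is, $m=2$), distances are taken in the maximum norm, and $R^*=100R$. Fix a tree $\cR$ with top $Q_0$. Let $u_{Q_0}=0$. For the other $R\in\cR$, let $u_R$ be the solution in $R^*$ used in Lemma \ref{betaS}(i). Then $\gamma_R=\ell(R)^{-1}\|f-u_R\|_{R^*}$ satisfies
\[
\sum_{R\in\cR}\gamma_R^2\le C\cS_a(f)^2+\ell(Q_0)^{-2}\|f\|^2 .
\]
Any finite set of dyadic cubes lies in $2^n$ arbitrarily large ones. So by Lemma \ref{betaS}(ii) it suffices to show that
\begin{equation}\label{goal}
\sum_{R\in\cR}\beta_{a'}(f,3R)^2\le C_{\kappa,B}\sum_{R\in\cR}\gamma_R^2 .
\end{equation}
Let $\delta>0$ be a small structural constant. Split $\cR$ by taking as successors of $Q$ the maximal $R$ with $\|\nabla(u_R-u_Q)\|_{2,99R}>\delta r$. Fix $Q\in\cT$. Put $\Gamma^2=\sum_{R\in\cR_Q}\gamma_R^2$ and $F=(f-u_Q)\chi_{Q^*}$, and let $\tilde a$ be the shift of $a$ by $u_Q$.

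\emph{Step 1: stopping $F$ at the bottom of the tree.} Let $d(x)=\min_{R\in\cR_Q}(\ell(R)+\dist(x,R))$. The \emph{Whitney cubes} are the maximal dyadic $S$ with $\inf_Sd\ge20\ell(S)$. They tile $\R^n$, and $17\ell(S)\le d\le45\ell(S)$ on $7S$. So if $7S$ meets $7S'$, then $S$ and $S'$ have comparable size.

Call a dyadic cube \emph{large} if it contains a Whitney cube. The cubes of $\cR_Q$ and the successors of $Q$ are large. If $P$ is large and $\ell(P)\le\ell(Q)$, there is $R\in\cR_Q$ with $\ell(P)\le\ell(R)\le45\ell(P)$ and $7P\subset99R$; put $v_P=u_R-u_Q$. If $\ell(P)>\ell(Q)$, put $v_P=0$. In both cases $v_P$ is a solution for $\tilde a$ in $7P$. With $e_P=\ell(P)^{-1}\|F-v_P\|_{7P}$, we have
\begin{equation}\label{vP}
\|\nabla v_P\|_{2,7P}\le C\delta r,\qquad\sum_{P\text{ large}}e_P^2\le C\Gamma^2 .
\end{equation}
Indeed, each $R$ is used a bounded number of times, and the cubes larger than $Q$ give a geometric series.

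Take a partition of unity $\{\chi_S\}$ indexed by the Whitney cubes, with $\chi_S$ supported in $2S$ and $|\nabla\chi_S|\le C/\ell(S)$. Put $g=\sum\chi_Sv_S\in H^1(w)$. Let $\bar e_S$ be the sum of the $e_{S'}$ for which $2S'$ meets $5S$. Caccioppoli's inequality for $v_{S'}-v_S$ gives
\begin{equation}\label{glue}
\ell(S)^{-1}\big(\|F-g\|_S+\|g-v_S\|_{5S}\big)+\|\nabla(g-v_S)\|_{5S}\le C\bar e_S .
\end{equation}
If $P$ is large and $S$ meets $P^*$, then $\ell(S)\le C\ell(P)$. Summing a geometric series for each $S$, we get
\begin{equation}\label{Fg}
\sum_{P\text{ large}}\ell(P)^{-2}\|F-g\|^2_{P^*}\le C\Gamma^2 .
\end{equation}

\emph{Step 2: $\|\nabla g\|\le C_\kappa\Gamma$.} By \eqref{vP} and \eqref{Fg}, the sum of $\beta_{\tilde a}(g,3P)^2$ over the large cubes is at most $C\Gamma^2$. Every other dyadic $P$ lies in a Whitney cube $S$. Let $\chi$ be a cutoff equal to $1$ on $3S$ and supported in $5S$. Apply Theorem \ref{approx}, Proposition \ref{equiv} and Lemma \ref{betaS}(i) to $\chi(g-v_S)$ and the shift of $\tilde a$ by $v_S$. By \eqref{glue}, $\sum_{P\subset S}\beta_{\tilde a}(g,3P)^2\le C_\kappa\bar e_S^2$. Hence $\cS_{\tilde a}(g)\le C_\kappa\Gamma$.

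Put $H=\sum\chi_S\nabla v_S$. By \eqref{glue}, $\|\nabla g-H\|\le C\Gamma$. By Lemma \ref{meyers}(i), \eqref{vP} and \eqref{glue},
\[
\int|H|^p\,dw\le C(\delta r)^{p-2}\sum_S\|\nabla v_S\|^2_{4S}\le C(\delta r)^{p-2}\big(\|\nabla g\|^2+\Gamma^2\big).
\]
Therefore $\int_{\{|\nabla g|>cr\}}|\nabla g|^2dw\le C\Gamma^2+C\delta^{p-2}\|\nabla g\|^2$. For small $\delta$, Lemma \ref{pert} applied to $\tilde a$ proves the claim.

\emph{Step 3: counting.} Let $P$ be a successor of $Q$. The stopping condition, Caccioppoli's inequality and \eqref{poinc} give
\[
\delta r\le C\inf_PM_q\nabla g+Cw(P)^{-1/2}\big(\gamma_P+\ell(P)^{-1}\|F-g\|_{P^*}\big).
\]
The successors are disjoint. So by Step 2 and \eqref{Fg}, $r^2\sum_Pw(P)\le C_\kappa\Gamma^2+C\sum_P\gamma_P^2$. Summing over $Q$,
\begin{equation}\label{count2}
r^2w(\cT\setminus\{Q_0\})\le C_\kappa\sum_{R\in\cR}\gamma_R^2 .
\end{equation}

\emph{Step 4: changing the field.} Let $u'$ be the solution for $a'$ in $u_Q+H^1_0(Q^*)$. By \eqref{res}, $\|\nabla(u_Q-u')\|^2_{Q^*}\le CB^2r^2w(Q)$, and $u'=u_Q=0$ if $Q=Q_0$. On $Q^*$ we have
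\[
f-u'=(F-g)+(g+u_Q-u').
\]
Use \eqref{Fg} for the first term. Extend $u_Q-u'$ by zero, and apply the upper bound to the second term and the shift of $a'$ by $u'$, as in Step 2. This gives
\[
\sum_{R\in\cR_Q}\beta_{a'}(f,3R)^2\le C_\kappa\big(\Gamma^2+B^2r^2w(Q)\big),
\]
where the last term is absent for $Q=Q_0$. Now \eqref{goal} follows from \eqref{count2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $s$ and $\rho$ denote powers of $2$. Put $a^\rho=a_\rho-a_\rho(\cdot,0)\in\cM$ and $a^0=a$. Then $|a^\rho-a|\le2\Lambda\rho$. By \eqref{moll}, the function $\epsilon$ of $a^\rho$ is at most $\epsilon(s)$ at every $s$, and at most $C\epsilon(\rho)s/\rho$ for $s<\rho$.

Fix a small $\eta'>0$ and a large power $B$ of $2$. Let $\rho_0=0$, and let $\rho_{i+1}$ be the least power of $2$ with $\sum_{\rho_i\le s<\rho_{i+1}}\epsilon(s)>\eta'$. This sequence ends with some $\rho_J$, where $J\le2\kappa/\eta'$.

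We estimate $\mu(\rho_{i+1}/B)$ for the field $a^{\rho_i}$ by \eqref{mu}. The terms with $s\ge\rho_{i+1}/2$ give $CB^{-\theta}$, and those with $\rho_i\le s<\rho_{i+1}/2$ give $C\eta'$. The terms with $s<\rho_i$ give $C\epsilon(\rho_i)\le C\eta'$ if $\rho_{i+1}>2\rho_i$, and $CB^{-\theta}$ if $\rho_{i+1}=2\rho_i$. Likewise, the last field $a^{\rho_J}$ has $\mu(r)\le C\eta'$ for all $r\in2^{\mathbb Z}$. Choose $\eta'$ and $B$ so that all these values of $\mu$ are at most $\mu_0$.

Let $f\in H^1(w)$. Apply Lemma \ref{pert} to $a^{\rho_J}$ with $r\to\infty$. Then apply Lemma \ref{step} $J$ times, noting that $|a^{\rho_i}-a^{\rho_{i+1}}|\le4\Lambda\rho_{i+1}$. We get
\[
\|\nabla f\|\le C\cS_{a^{\rho_J}}(f)\le C_\kappa\cS_{a^{\rho_{J-1}}}(f)\le\dots\le C_\kappa\cS_a(f).
\]
If $f\in L^2(w)$ and $\cS(f)<\infty$, apply this to $J_sf$. By \eqref{SJ}, $\|\nabla J_sf\|$ stays bounded as $s\to0$, so $f\in H^1(w)$. Theorem \ref{approx} and Proposition \ref{equiv} give the remaining assertions.
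\end{proof}

\section{A Counterexample}\label{s:counter}

We now prove Theorem \ref{counter}. The construction starts from triangular truncation, as does McIntosh's abstract counterexample \cite{Mc}. We turn it into a martingale by conjugating with random signs, a device known from the theory of matrix paraproducts (see \cite{NPTV}). In the linear case this gives a bound that is large, but finite for each $N$. Nonlinearity lets us repeat the construction inside itself without increasing $N$.

Fix a small $\tau\le1/32$. Let $h$ be a random $8\tau$-Lipschitz map of $\R^N$, depending on a finite ordered list of independent signs. Let $\mathbb E_t$ be the expectation given the first $t$ signs, and let $q_t$ be the fixed point of the contraction $\mathbb E_th$. Put $V(h)=\mathbb E\sum_t|q_t-q_{t-1}|^2$.

\begin{lemma}\label{gadget}
For some $N=N(\tau)$ there are such maps $h_l$, $l\ge1$, smooth and supported in the unit ball, with $V(h_l)\ge c\,2^l$ and $|\partial^2h_l|\le C^l$. Here $c$ and $C$ depend on $\tau$.
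\end{lemma}

\begin{proof}
We work in $\mathbb C^M=\R^N$, $N=2M$. Let $H$ have entries $1/(\pi(i-j))$ off the diagonal and $0$ on it, so that $\|H\|\le1$. Let $v=\tau M^{-1/2}(1,\dots,1)$, and let $P_t$ be the projection on the first $t$ coordinates. For $|z|\le\tau$, define $y_t$ by
\[
y_t=P_t(zHy_t+v).
\]
Then $|y_t|\le2\tau$, and $y_t$ is holomorphic in $z$. The derivative at $z=0$ of its $t$th coordinate $y_t(t)$ is at least $\pi^{-1}\tau M^{-1/2}\log t$. By Parseval's identity we can fix $z$, with $|z|=\tau$, such that $\sum_t|y_t(t)|^2\ge c\tau^4\log^2M$.

The terms with $|y_t(t)|\le\tau M^{-1/2}$ contribute at most $\tau^2$, and the others fall into $O(\log M)$ dyadic ranges. So for large $M$ there are $\delta\le2\tau$ and a set $\Theta$ of indices with
\[
|y_t(t)|\ge\delta\quad(t\in\Theta),\qquad\delta^2\,\#\Theta\ge128 .
\]
Since $y_s(t)=0$ for $s<t$, the points $y_t$, $t\in\Theta$, are $\delta$-separated.

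Define a map equal to $zHy_t+v$ on $B(y_t,\delta/4)$ for $t\in\Theta$, and to $0$ on $\{|q|\ge1/2\}$. It is $8\tau$-Lipschitz on this set. Extend it by Kirszbraun's theorem and mollify at scale $\delta/8$. We obtain a smooth $8\tau$-Lipschitz map $g$, supported in the unit ball and equal to $zHy_t+v$ on $\overline B(y_t,\delta/8)$.

Let $\Sigma$ be the diagonal matrix of independent signs $s_1,\dots,s_M$, and put $h_1(q)=\Sigma g(\Sigma q)$. For $t\in\Theta$, the vector $\Sigma y_t$ depends only on $s_1,\dots,s_t$, and
\begin{equation}\label{fix}
\mathbb E_t\,\Sigma(zHy_t+v)=\Sigma P_t(zHy_t+v)=\Sigma y_t .
\end{equation}
So $q_t=\Sigma y_t$ for these $t$, and $V(h_1)>0$.

Given $h_l$, take independent copies $h_l^{(t)}$, $t\in\Theta$, and put
\[
h_{l+1}(q)=\Sigma g(\Sigma q)+\frac\delta8\sum_{t\in\Theta}h_l^{(t)}\Big(\frac8\delta(q-\Sigma y_t)\Big).
\]
We list the signs of $h_l^{(t)}$ immediately after $s_t$. The new terms are supported in disjoint balls, on each of which the first term is constant. Hence $h_{l+1}$ is still $8\tau$-Lipschitz, and its second derivatives grow by at most the factor $8/\delta$.

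The fixed points $q^{(t)}_i$ of $h^{(t)}_l$ lie in the unit ball. By \eqref{fix}, while the signs of $h^{(t)}_l$ are being revealed, the fixed point for $h_{l+1}$ is $\Sigma y_t+\frac\delta8q^{(t)}_i$. Therefore $V(h_{l+1})\ge\#\Theta\,(\delta/8)^2V(h_l)\ge2V(h_l)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Let $h(x,q)$, $0\le x<1$, be measurable in $x$, bounded by $1$ and $8\tau$-Lipschitz in $q$. Extend it by the constant $-\int_0^1h(y,0)\,dy$ for $1\le x<2$, and by $0$ elsewhere. Then $f(x)=\int_{-\infty}^xh(y,0)\,dy$ is Lipschitz and compactly supported, and $\|f'\|_2\le2$.

Let $a(x,\cdot)$ be the inverse of $q\mapsto q-h(x,q)+h(x,0)$. Then $a(x,0)=0$, and $a(x,\xi)-\xi$ has Lipschitz constant at most $8\tau/(1-8\tau)$. This is at most $\varepsilon$ for small $\tau$.

For a dyadic interval $I$, let $q_I$ be the fixed point of $q\mapsto\av{h(\cdot,q)}_I$. Let $q^j$ be the function equal to $q_I$ on each $I$ of length $2^j$. We claim that
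\begin{equation}\label{qv}
\sum_j\|q^j-q^{j+1}\|^2\le C\cS(f)^2 .
\end{equation}
With the notation of Section \ref{s:sq}, put $v_j=g_j-f$ and $\sigma_j=a(g_j')$. Then
\[
v_j'=\sigma_j-h(x,\sigma_j),\qquad\sigma_j'=4^{-j}v_j .
\]
Let $|I|=2^j$. Averaging the first identity over $I$ gives $|\sigma_j-q_I|\le C|\av{v_j'}_I|+C\operatorname{osc}_I\sigma_j$ on $I$. The second identity gives $\sum_I|I|(\operatorname{osc}_I\sigma_j)^2\le\gamma_j^2$.

To bound the means, write $v_j=\sum_{i\le j}d_i$, where $d_i=g_i-g_{i-1}$. By \eqref{incr} and Sobolev's inequality on intervals of length $2^i$, we have $\sum_{k\in\mathbb Z}|d_i(k2^i)|^2\le C2^i\gamma_i^2$. Since $\av{v_j'}_I$ is a difference quotient of $v_j$ at points of $2^j\mathbb Z$, it follows that
\[
\|\sigma_j-q^j\|\le C\sum_{i\le j}2^{(i-j)/2}\gamma_i .
\]
Also $\|\sigma_j-\sigma_{j+1}\|\le C\gamma_j$ by \eqref{incr}. This proves \eqref{qv}.

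Now realize the signs as the Rademacher functions on $[0,1)$, and take $h=h_l$. By \eqref{qv} and Lemma \ref{gadget}, $\cS(f)^2\ge c\,2^l$. Since $a(x,\xi)-\xi$ is bounded, $\omega(r)\le C\min(1,r,C^lr^2)$, and so $\kappa(\infty)\le Cl$. By Proposition \ref{equiv}, this is the second assertion.

For the first, let $h$ be a copy of $h_{2l}$, rescaled in $x$, on each interval $[2^{-l},2^{1-l})$, $l\ge1$. The left side of \eqref{qv} is then at least $c\sum_l2^{-l}4^l=\infty$. Hence $f\notin D(L^{1/2})$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AFK} S. Armstrong, S. Ferguson and T. Kuusi, \emph{Homogenization, linearization, and large-scale regularity for nonlinear elliptic equations}, Comm. Pure Appl. Math. 74 (2021).
\bibitem{AEN} A. Ataei, M. Egert and K. Nystr\"om, \emph{The Kato square root problem for weighted parabolic operators}, arXiv:2209.11104.
\bibitem{AHLMT} P. Auscher, S. Hofmann, M. Lacey, A. McIntosh and Ph. Tchamitchian, \emph{The solution of the Kato square root problem for second order elliptic operators on $\R^n$}, Ann. of Math. 156 (2002).
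\bibitem{AHMT} P. Auscher, S. Hofmann, A. McIntosh and Ph. Tchamitchian, \emph{The Kato square root problem for higher order elliptic operators and systems on $\R^n$}, J. Evol. Equ. 1 (2001).
\bibitem{ARR} P. Auscher, A. Ros\'en and D. Rule, \emph{Boundary value problems for degenerate elliptic equations and systems}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).
\bibitem{AT} P. Auscher and Ph. Tchamitchian, \emph{Square root problem for divergence operators and related topics}, Ast\'erisque 249 (1998).
\bibitem{Ba1} V. Barbu, \emph{A class of boundary problems for second order abstract differential equations}, J. Fac. Sci. Univ. Tokyo 19 (1972).
\bibitem{Ba2} V. Barbu, \emph{Nonlinear semigroups and differential equations in Banach spaces}, Noordhoff, 1976.
\bibitem{Br1} H. Brezis, \emph{\'Equations d'\'evolution du second ordre associ\'ees \`a des op\'erateurs monotones}, Israel J. Math. 12 (1972).
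\bibitem{Br2} H. Brezis, \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}, North-Holland, 1973.
\bibitem{BR} G. Brocchi and A. Ros\'en, \emph{Global quadratic estimates for degenerate elliptic operators on cylinders}, arXiv:2607.14902.
\bibitem{CMM} R. Coifman, A. McIntosh and Y. Meyer, \emph{L'int\'egrale de Cauchy d\'efinit un op\'erateur born\'e sur $L^2$ pour les courbes lipschitziennes}, Ann. of Math. 116 (1982).
\bibitem{CR1} D. Cruz-Uribe and C. Rios, \emph{The solution of the Kato problem for degenerate elliptic operators with Gaussian bounds}, Trans. Amer. Math. Soc. 364 (2012); arXiv:0907.2947.
\bibitem{CR2} D. Cruz-Uribe and C. Rios, \emph{The Kato problem for operators with weighted ellipticity}, Trans. Amer. Math. Soc. 367 (2015).
\bibitem{DS} G. David and S. Semmes, \emph{Singular integrals and rectifiable sets in $\R^n$}, Ast\'erisque 193 (1991).
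\bibitem{Do} J. Dorronsoro, \emph{A characterization of potential spaces}, Proc. Amer. Math. Soc. 95 (1985).
\bibitem{FKS} E. Fabes, C. Kenig and R. Serapioni, \emph{The local regularity of solutions of degenerate elliptic equations}, Comm. Partial Differential Equations 7 (1982).
\bibitem{Ha} L. Haardt, \emph{The Kato square root property for fractional elliptic operators in divergence form}, arXiv:2611.06391.
\bibitem{Hy} M. Hyde, \emph{Quantitative harmonic approximations and Dorronsoro's theorem in metric measure spaces}, arXiv:2603.17590.
\bibitem{Kato} T. Kato, \emph{Fractional powers of dissipative operators}, J. Math. Soc. Japan 13 (1961).
\bibitem{KP} S. Kwapie\'n and A. Pe\l czy\'nski, \emph{The main triangle projection in matrix spaces and its applications}, Studia Math. 34 (1970).
\bibitem{Le} A. Lerner, \emph{A simple proof of the $A_2$ conjecture}, Int. Math. Res. Not. (2013).
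\bibitem{Mc} A. McIntosh, \emph{On the comparability of $A^{1/2}$ and $A^{*1/2}$}, Proc. Amer. Math. Soc. 32 (1972).
\bibitem{NPTV} F. Nazarov, G. Pisier, S. Treil and A. Volberg, \emph{Sharp estimates in vector Carleson imbedding theorem and for vector paraproducts}, J. Reine Angew. Math. 542 (2002).
\bibitem{Ny} K. Nystr\"om, \emph{The kinetic Kato square root problem}, arXiv:2611.03104.
\bibitem{Pe} V. Peller, \emph{Hankel operators in the perturbation theory of unitary and self-adjoint operators}, Funct. Anal. Appl. 19 (1985).
\bibitem{Wi} M. Wilson, \emph{Weighted Littlewood--Paley theory and exponential-square integrability}, Lecture Notes in Math. 1924, Springer, 2008.
\bibitem{ZG} A. Zatorska-Goldstein, \emph{Very weak solutions of nonlinear subelliptic equations}, Ann. Acad. Sci. Fenn. Math. 30 (2005).
\end{thebibliography}
\end{document}
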